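\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The nematic phase of long hard rods,\\ up to the edge of close packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider hard rods of length $k$ on the square lattice, at activity $z$. For large $k$ we prove nematic order throughout the range $Kk^{-2}\le z\le (k/(K\log k))^k$, where $K$ is an absolute constant. There are exactly two extremal periodic Gibbs states, one horizontal and one vertical, and both are translation invariant. Earlier results required $zk\ll1$, that is, a small packing fraction. The present range extends until the fraction of uncovered sites is of order $k^{-2}\log k$. We also show that the almost perfect alignment of the rods is lost for $z\ge((1+\delta)k/\log k)^k$, so the range is optimal up to the value of $K$. The proof combines Pirogov--Sinai theory with a Schur test for the interfaces between the two orientations.
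\end{abstract}

\section{Introduction}

Onsager \cite{O} argued that elongated molecules can align for purely entropic reasons. The result is a nematic phase, in which rotation symmetry is broken and translation symmetry is not. The simplest lattice version of his problem is the gas of non-overlapping $k\times1$ rods on $\Z^2$. For $k\ge7$, simulations indicate three regimes \cite{GD}: as the activity $z$ grows, the gas is isotropic, then nematic, and then disordered again near the maximal density $1/k$. For large $k$ the first transition is expected at $z$ of order $k^{-2}$. Shah, Dhar and Rajesh \cite{SDR} gave a non-rigorous argument that places the second at $z^{1/k}\simeq k/\log k$.

Disertori and Giuliani \cite{DG} proved that the nematic phase exists when $k^{-2}\ll z\ll k^{-1}$. The upper restriction comes from a cluster expansion for the gas of parallel rods, and it forces the rods to cover a small fraction of the lattice. He \cite{He} recently made the method quantitative and extended it to rectangles, in the same regime. He lists the enlargement of this range as an open problem.

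Here we prove nematic order in the whole predicted range, up to constants, and we classify the periodic Gibbs states in it. We also prove that the almost perfect alignment fails just beyond the threshold predicted in \cite{SDR}. Together, the two results locate the end of the aligned regime at
\[
\log z=k\log(k/\log k)+O(k).
\]
We do not obtain the sharp constant: our two bounds on $z^{1/k}$ differ by a fixed factor. Nor do we determine the order of the second transition, or exclude some weaker orientational order beyond it.

\head{\it Previous results.}
Ioffe, Velenik and Zahradn\'ik \cite{IVZ} proved nematic order for polydisperse lattice rods. The method of \cite{DG} was applied to hard plates in \cite{DGJ}. For dimers with an aligning attraction, nematic order was proved by Jauslin and Lieb \cite{JL}; see also \cite{Al,He2}. Hadas and Peled \cite{HP} proved columnar order for $2\times2$ squares, using reflection positivity.

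We borrow several ideas. Pirogov--Sinai theory \cite{PS} around a restricted ensemble goes back to \cite{BKL}, and an exactly solved one-dimensional reference system is used in \cite{Al,JL}. Our block decomposition resembles the polymer expansion for tensor networks mentioned in \cite{KR}. The truncation of contour activities and the scheme for classifying periodic states are due to Zahradn\'ik \cite{Z}. In the dilute regime we use the empty-tile argument of \cite{DG}. The lower bound in Section~\ref{s8} is the strip construction of Dhar and Rajesh \cite{DR}, used as in \cite{SDR}. The main new ingredient is the interface estimate of Section~\ref{s6}.

\head{\it Summary.}
Section~\ref{s2} introduces the model and the idea of the proof, and Section~\ref{s3} states the theorems. Section~\ref{s4} defines the contours. Section~\ref{s5} proves convergence of the contour expansion, assuming a Peierls bound, and Section~\ref{s6} proves that bound. Sections~\ref{s7} and~\ref{s8} complete the proofs of the two theorems.

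\section{The model}\label{s2}

A rod is a set of $k$ consecutive sites in a row or a column of $\Z^2$. A configuration is a set of disjoint rods, and its uncovered sites are called vacancies. A configuration of $j$ rods has weight $z^j$. Define $p,q\in(0,1)$ and $\theta$ by
\begin{equation}
p+q=1,\qquad z=q\,p^{-k},\qquad \theta=\min\{p,kq\}.
\end{equation}
Adding a rod removes $k$ vacancies, so we may equally give weight $p$ to each vacancy and $q$ to each rod. If only horizontal rods are allowed, each row is then a word with independent letters: a vacancy with probability $p$, a rod with probability $q$.

\head{Main result.} {\it For large $k$ the system is nematic whenever the number $\rho$ of rods per site satisfies $\rho\gg k^{-2}$ and $k^{-1}-\rho\gg k^{-3}\log k$.}

\head{Sketch of the proof.}
Take blocks much larger than the one-dimensional correlation length. A block containing only parallel rods almost decouples from its neighbours, and this leads to a contour model.

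The difficulty is the Peierls bound. Near the top of the range we can extract a cost of only about $p$ per unit length of interface, whereas staircase-shaped interfaces have entropy of order one per unit length. However, a strip of parallel rods copies the staircase on one side to the other side, up to the vacancies it contains. We therefore fix only a bounded number of integers for each $k\times k$ square along the interface, at a price $k^{O(1)}$. The rest is generated by a sweep across the lattice in which $p$ and $q$ act as probabilities.

A sweep from the left overcounts where a vertical domain narrows, and a sweep from the right overcounts where it widens. The Cauchy--Schwarz inequality balances the two and leaves a gain $e^{-cpk}$ per square. This beats $k^{O(1)}$ when $pk\gg\log k$.

\section{Main results}\label{s3}

\head{Definitions.}
A Gibbs state is a probability measure on configurations that satisfies the Dobrushin--Lanford--Ruelle equations for the weights above. It is periodic if it is invariant under a finite-index group of translations. Let $\nu_+$ be the measure with only horizontal rods, in which the rows are independent stationary words as in Section~\ref{s2}. Let $\nu_-$ be its reflection in the diagonal. Under $\nu_\pm$ a site is vacant with probability $p/(p+kq)$.

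\begin{theorem}\label{t1}
There are absolute constants $K,k_0,c>0$ such that, if $k\ge k_0$ and
\begin{equation}\label{range}
Kk^{-2}\le z\le\Big(\frac{k}{K\log k}\Big)^{k},
\end{equation}
then there are two distinct Gibbs states $\mu_\pm$, exchanged by reflection in the diagonal, with the following properties.
\begin{itemize}
\item[(a)] They are invariant under all lattice translations, and covariances of local observables decay exponentially with the distance.
\item[(b)] For every event $E$ determined by the rods that meet a given $k\times k$ square,
\[
|\mu_\pm(E)-\nu_\pm(E)|\le e^{-c\theta k}.
\]
In particular, under $\mu_+$ the square meets a vertical rod with probability at most $e^{-c\theta k}$.
\item[(c)] Every periodic Gibbs state is a convex combination of $\mu_+$ and $\mu_-$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t2}
There is an absolute constant $c>0$ with the following property. Let $0<\delta<1$, $k\ge k_0(\delta)$ and $z\ge((1+\delta)k/\log k)^k$. In every Gibbs state, almost surely, the $k\times k$ squares that meet rods of both orientations have lower density at least $c\delta$ among all $k\times k$ squares.
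\end{theorem}

\head{Remarks.}
\begin{enumerate}
\item For large $k$, \eqref{range} implies
\begin{equation}\label{range2}
qk^2\ge K/2,\qquad pk\ge (K/2)\log k .
\end{equation}
The exponent $\theta k$ is about $zk^2$ in the regime of \cite{DG}. It is of order $k$ at any fixed packing fraction in $(0,1)$.
\item By (c), the density is continuous in $z$ on \eqref{range}. It is at most $z$ at the lower end, and (b) determines it at the upper end. So the theorem covers all densities $Kk^{-2}\le\rho\le k^{-1}-Ck^{-3}\log k$, for a suitable constant $C$.
\item A rod intersects $k^2+2k-2$ other rods. By Dobrushin's criterion \cite[Ch.~6]{FV}, the Gibbs state is unique for $z\le1/(k^2+2k)$. Thus the lower end of \eqref{range} also has the correct order.
\end{enumerate}

Below, $C$ and $c$ are positive absolute constants that may change from line to line, and $k$ is large. Until Section~\ref{s8} we assume \eqref{range2}. The constant $K$ is chosen last.

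\section{The contour theory}\label{s4}

Set $\ell=\lfloor k/10\rfloor$ and
\[
L=\ell\lceil\theta k\rceil^2\quad\text{if }q\le k^{-5/4},\qquad L=\ell k^8\quad\text{otherwise}.
\]
In both cases $L\ge10k$.

\head{The oriented system.}
Consider the walk from $0$ with steps $1$ and $k$, taken with probabilities $p$ and $q$. Let $u(h)$ be the probability that it visits $h$.

The \emph{state} of a lattice edge is $0$ if no rod crosses it. Otherwise it is the number of sites of that rod lying to the right of, or above, the edge. Along a row of horizontal rods the states form a Markov chain, with $T(0,0)=p$, $T(0,k-1)=q$ and $T(i,i-1)=1$ for $i\ge1$. Its stationary law is
\[
\pi(0)=\pi_0:=(1+(k-1)q)^{-1},\qquad \pi(i)=q\pi_0\quad(1\le i<k).
\]

Call an end of an interval open if a rod may cross it, and closed otherwise. Give each open end a factor $\pi_0^{1/2}$. The total weight of the configurations of collinear rods meeting an interval of $h$ sites is then
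\begin{equation}\label{interval}
u(h),\qquad \pi_0^{1/2},\qquad 1
\end{equation}
for zero, one and two open ends respectively. If $j$ given sites must be vacant, the weight is at most $p^j$.

\begin{lemma}\label{l1}
For every $p$ and every $h\ge0$,
\begin{equation}\label{renewal}
u(h)+q\sum_{h-k<i<h}u(i)=1,\qquad u(h)\ge p^k.
\end{equation}
For every $p$ and every $h\ge\ell$,
\begin{equation}\label{gain}
u(h)\le e^{-c\theta},\qquad \pi_0(1+q\ell)\le e^{-c\theta}.
\end{equation}
Under \eqref{range2}, $|T^L(i,j)/\pi(j)-1|\le e^{-2\theta k}/L$ for all $i,j$.
\end{lemma}

\begin{proof}
The walk either visits $h$ or jumps over it. It always visits $(h-k,h]$, and from there it may continue by unit steps. This gives \eqref{renewal}.

The second bound in \eqref{gain} is immediate. For the first, use $u(h)=pu(h-1)+qu(h-k)$. If $q\ge1/4$, induction gives $u(h)\le\max\{p,q+p^k\}\le1-p/4$ for $h\ge1$. If $q<1/4$ and $u(h)\ge1/2$, then $u(h-i)\ge u(h)-iq\ge1/4$ for $i\le\min\{\ell,1/(4q)\}$. Now \eqref{renewal} gives $1-u(h)\ge c\min\{1,kq\}$.

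For the last claim, note that $\pi\ge k^{-2}$. If $q\le k^{-5/4}$, then $T^k(i,0)\ge p^k\ge1-k^{-1/4}$. Hence $T^L(i,\cdot)$ is within $k^{-\lfloor L/k\rfloor/4}$ of $\pi$ in total variation, which suffices.

If $q>k^{-5/4}$, couple the numbers of vacancies that precede the successive rods in two copies of the chain. Let them be $(0,1)$ or $(1,0)$ with probability $pq$ each, and equal otherwise. The offset between the copies is a lazy simple random walk. It starts at distance less than $k$ from $0$ and moves with probability $2pq\ge k^{-5/4}$. With probability $1-o(1)$ it hits $0$ within $k^4$ rods, and these occupy at most $k^6$ sites. So $T^L(i,\cdot)$ is within $2^{-k^2}$ of $\pi$, which again suffices.
\end{proof}

\head{Definition 1: blocks and labels.}
Pave $\Z^2$ with \emph{tiles} of side $\ell$ and \emph{blocks} of side $L$, both grids having a corner at the origin. Two tiles, or two blocks, are adjacent if they share a side or a corner. Connectedness refers to this relation. If $\Lambda$ is a union of blocks, $|\Lambda|$ is their number.

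Let $\sigma$ be the collection of states of the edges leaving a block. Weigh a configuration in the block by $p$ per vacancy and $q$ per rod whose left or bottom end lies in the block. Let $H_+(\sigma)$ be the total weight of the nonempty, purely horizontal configurations with boundary states $\sigma$. If $\sigma$ vanishes on the top and bottom sides, let $P_+(\sigma)$ be the product of $\pi(\sigma_e)$ over the edges $e$ on the right side. Otherwise let $P_+(\sigma)=0$. Define $H_-$ and $P_-$ by reflection.

The empty block has weight $p^{L^2}\le p^{L(L-k)}u(L)^L\le e^{-2\theta k}u(L)^L$. With $\varepsilon=e^{-\theta k}$, Lemma~\ref{l1} therefore gives
\begin{equation}\label{rankone}
(1-\varepsilon)P_\pm\le H_\pm\le(1+\varepsilon)P_\pm,\qquad p^{L^2}\le\varepsilon H_+(0).
\end{equation}

Given the rods, we label the blocks independently. A nonempty block meeting only horizontal rods gets the label $+$ with probability $(1-\varepsilon)P_+/H_+\ge1-2\varepsilon$. The label $-$ is defined symmetrically. Every other block gets the label $0$.

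\head{Definition 2: domains.}
A \emph{domain} is a finite union $\Gamma$ of blocks, with a sign on each connected component of its complement. The sides on the boundary of $\Gamma$ inherit these signs. We require that no block has sides of both signs.

Let $\Omega(\Gamma)$ consist of the configurations of rods meeting $\Gamma$ in which blocks with a $+$ side meet no vertical rod, and blocks with a $-$ side meet no horizontal rod. An \emph{open edge} is a horizontal edge through a $+$ side or a vertical edge through a $-$ side. In each row or column, half of the open edges enter $\Gamma$ and half leave it. If there are $b$ open edges and $\omega\in\Omega(\Gamma)$ has $v$ vacancies in $\Gamma$, set
\begin{equation}
w(\omega)=\pi_0^{b/2}p^{v}q^{|\omega|}.
\end{equation}
This weight is invariant under the lattice symmetries, provided the signs are flipped whenever the two axes are exchanged.

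\head{Definition 3: contours.}
A block is \emph{$\pm$-correct} if it and its eight neighbours all have the label $\pm$. A \emph{contour} $\gamma$ is a connected component $\Gamma$ of the incorrect blocks, together with its labels. We write $|\gamma|=|\Gamma|$.

The inner boundary of a finite connected set with connected complement is connected, and so is its outer boundary. Hence, for finite $\Gamma$, the label is constant along the boundary of each component of the complement \cite[Sec.~7.2]{FV}. This makes $\Gamma$ a domain. The bounded components are the \emph{interiors} of $\gamma$, and the sign of the unbounded one is the sign of $\gamma$. Put
\begin{equation}
\varphi(\gamma)=(1-\varepsilon)^{-|\gamma|}\sum_{\omega\in\Omega(\Gamma)}w(\omega)\,\Prob(\text{the labels are those of }\gamma\mid\omega).
\end{equation}

Throughout, $\Lambda$ denotes a finite union of blocks with connected complement. The \emph{$\pm$ boundary condition} is the event that the blocks of $\Lambda$ adjacent to $\Lambda^c$ are $\pm$-correct.

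\begin{lemma}\label{l2}
In any Gibbs state, condition on the $\pm$ boundary condition and on the labels outside $\Lambda$. The resulting law $\mu_\Lambda^\pm$ of the rods and labels in $\Lambda$ depends neither on the state nor on the outer labels. A labelling has probability $Z_\pm(\Lambda)^{-1}\prod_\gamma\varphi(\gamma)$, where the product is over its contours in $\Lambda$ and $Z_\pm(\Lambda)$ is the normalization. Given the labels, the rods in distinct contours and the states on sides between correct blocks are independent.
\end{lemma}

\begin{proof}
Blocks interact only through the states of their common edges. Summing over the inside of a block labelled $\pm$ gives $(1-\varepsilon)P_\pm(\sigma)$, which is a product of functions of the four separate sides. So the weight factorizes across every such block. A side between two correct blocks sums to $1$. The sides between correct blocks and a contour produce the restriction to $\Omega(\Gamma)$, a factor $\pi_0$ for each entering open edge, and a factor $q$ for each entering rod. This gives the weight $w$.
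\end{proof}

\section{Convergence of the contour expansion}\label{s5}

Two contours are \emph{compatible} if they neither overlap nor are adjacent. We use the following case of the Koteck\'y--Preiss theorem \cite{KP}. Suppose that contours have activities bounded by $e^{-\tau|\gamma|/2}$, with $\tau$ larger than an absolute constant. Then the logarithm of the partition function of pairwise compatible contours is an absolutely convergent sum over clusters. The clusters that contain a given block and have total size at least $j$ contribute at most $e^{-\tau j/4}$ in absolute value.

For a contour of sign $s$, set $\zeta(\gamma)=\varphi(\gamma)\prod_I Z_{-s}(I)/Z_s(I)$, the product being over its interiors $I$ of sign $-s$. Summing inside the external contours and iterating gives
\begin{equation}\label{polymer}
Z_s(\Lambda)=\sum\prod_\gamma\zeta(\gamma).
\end{equation}
The sum is over families of pairwise compatible contours of sign $s$ in $\Lambda$, none adjacent to $\Lambda^c$. Let $\partial\Lambda$ be the set of outer blocks adjacent to $\Lambda$.

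\begin{lemma}\label{l3}
Let the weights $\varphi\ge0$ be invariant under block translations, and under the diagonal reflection combined with a sign flip. Suppose that $\varphi(\gamma)\le e^{-\tau|\gamma|}$, with $\tau$ larger than an absolute constant. Then $\zeta(\gamma)\le e^{-\tau|\gamma|/2}$, and there is a number $f$ such that
\begin{equation}\label{stable}
\big|\log Z_\pm(\Lambda)-f|\Lambda|\big|\le|\partial\Lambda| .
\end{equation}
\end{lemma}

\begin{proof}
Following \cite{Z}, replace $\zeta$ in \eqref{polymer} by $\zeta'=\min\{\zeta,e^{-\tau|\gamma|/2}\}$. By the cluster expansion, the new partition functions satisfy \eqref{stable} with constants $f_\pm$. By symmetry $f_+=f_-$.

We prove \eqref{stable} for $Z_\pm$ by induction on $|\Lambda|$. The interiors $I$ of a contour in $\Lambda$ are smaller than $\Lambda$, and $\sum_I|\partial I|\le8|\gamma|$. Hence $\zeta(\gamma)\le e^{(16-\tau)|\gamma|}$. So $\zeta=\zeta'$ for all contours in $\Lambda$, which completes the induction.
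\end{proof}

\section{The activity of the contours}\label{s6}

We now verify the hypothesis of Lemma~\ref{l3}. Call a block of a domain \emph{mixed} if it meets a rod, and it or an adjacent block of the domain meets a perpendicular rod.

\begin{lemma}\label{l4}
For every contour, $\varphi(\gamma)\le e^{-c\theta k|\gamma|}$.
\end{lemma}

\begin{lemma}\label{l5}
For every domain $\Gamma$ and every $s\ge0$, the configurations in $\Omega(\Gamma)$ with at least $s$ mixed blocks have total weight at most $C^{|\Gamma|}e^{-c\theta ks}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l4}, given Lemma~\ref{l5}]
An empty block has label $0$, so it has no side on the boundary of $\Gamma$. By \eqref{rankone} we may replace it by a nonempty horizontal block and gain a factor $\varepsilon$. Thus
\[
\varphi(\gamma)\le2^{|\gamma|}\sum w(\omega)(3\varepsilon)^{y(\omega)} .
\]
Here the sum is over configurations without empty blocks that respect the labels $\pm$, and $y$ counts the $0$-blocks that meet rods of one orientation only.

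Each block of $\Gamma$ is mixed, or equal or adjacent to a $0$-block. Each $0$-block is mixed or counted by $y$. So either $y\ge|\gamma|/18$, or there are at least $|\gamma|/18$ mixed blocks. Apply Lemma~\ref{l5} with $s=0$ in the first case and $s=|\gamma|/18$ in the second, and recall that $\theta k\ge K/2$.
\end{proof}

We prove Lemma~\ref{l5} separately in three regimes. They are separated by $q=k^{-5/4}$ and by a small absolute constant $q=q_0$, chosen below.

\head{Proof of Lemma~\ref{l5} for $q\le k^{-5/4}$.}
Here $\theta=kq$. The centre of a rod is its $\lceil k/2\rceil$-th site. Perpendicular rods centred in equal or adjacent tiles would intersect. Give each tile of $\Gamma$ the spin $+$, $-$ or $0$, according as it contains centres of horizontal rods, of vertical rods, or of none. Nonzero adjacent spins agree.

There is a zero tile within two blocks of each mixed block. Otherwise all the tiles there would have one spin. A rod of the other orientation would then be centred outside $\Gamma$, and would cross a side whose sign is forbidden for that block.

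Fix the spins, with $j$ zeros. A \emph{run} is a maximal horizontal interval inside the $+$ tiles, or a maximal vertical interval inside the $-$ tiles. It ends at zero tiles or at open edges. We add an empty run at each open edge of a zero tile. Assign each rod to the run that contains its centre, or, if the centre is outside $\Gamma$, to the run at the open edge it crosses. Write
\[
p^vq^{|\omega|}=p^{L^2|\Gamma|}\prod_{r\in\omega}q\,p^{-|r\cap\Gamma|},
\]
and drop the exclusion between rods of different runs.

The rods overhang a closed end of a run by at most $k/2$ sites. Extend each run accordingly and use \eqref{interval}. A run with two open ends has weight $1$. A run with one open end has weight at most $(\pi_0p^{-k})^{1/2}$. A run with none has weight at most $u(h)p^{-k}$ for some $h\ge k-1$, and $u(h)\le1-(k-1)qp^k$ by \eqref{renewal}. Both bounds are at most $1+C(kq)^2$, and they occur for at most $4\ell j$ runs. The zero tiles contribute $p^{\ell^2j}$. So the total weight is at most
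\[
\exp\{C\ell j(kq)^2-q\ell^2j\}\le e^{-c\theta kj}.
\]
Given the zero tiles, there are at most $2^{8j+|\Gamma|}$ choices of spins. There are $|\Gamma|\lceil\theta k\rceil^4$ tiles, and $j\ge s/25$. Summing over the set of zero tiles proves the claim. \qed

\medskip
For the rest of this section $q>k^{-5/4}$, so that $L=\ell k^8$. A row of tiles is a \emph{band}, and a column of tiles is a \emph{slab}.

\head{Definition 4: chambers.}
Let $\omega\in\Omega(\Gamma)$. A \emph{pillar} is a column of a tile of $\Gamma$ that meets no horizontal rod. A \emph{chamber} is a maximal vertical interval of $\Gamma$ that meets no horizontal rod and contains a pillar. Blocks with a $-$ side consist of pillars. Every site of $\Gamma$ covered by a vertical rod lies in a chamber.

Each end of a chamber is followed by an open edge or by a \emph{cap}. A cap is a site of a horizontal rod, or a site just outside a $+$ side. A \emph{wall} is a tile containing a pillar that is horizontally adjacent to a horizontal rod. We choose one such pillar and rod for each wall. Let $N$ be the number of chambers with at least one cap, and put
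\[
n=\#\{\text{walls}\}+N/\ell .
\]

Since rods have length $k$,
\begin{equation}\label{convex}
\text{two pillars of one band at distance at most $k$ have only pillars between them.}
\end{equation}
So the pillars of a tile form an interval, and the tile is a wall unless this interval is empty or full. A cap lies in the tile just above or just below a pillar. Either one of these two tiles is a wall, or all $\ell$ columns contain caps. Hence at most $Cn$ tiles contain caps.

\begin{lemma}\label{l6}
{\rm(a)} There are at most $Cn$ mixed blocks.

{\rm(b)} Let $r$ be the rod chosen for a wall. Either at least $\ell$ columns of $r$ contain a cap in the band of $r$, or some tile crossed by $r$ meets no chamber.
\end{lemma}

\begin{proof}
(a) Suppose that two diagonally adjacent blocks of $\Gamma$ meet perpendicular rods. They cannot both have a side on the same outer block, so their common neighbours are in $\Gamma$. Thus each mixed block lies in a set of at most three blocks of $\Gamma$, joined along sides, that meets rods of both orientations. The chamber of the vertical rod has a cap or a pillar in this set. In the second case some pillar of the set is next to a column that is not a pillar, and this produces a wall or a cap.

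(b) In a column of $r$, a chamber meeting the band of $r$ has a pillar in one of the two neighbouring bands. Conversely, each such pillar produces a cap in the band of $r$. By \eqref{convex}, these columns form at most two intervals. If there are fewer than $\ell$ of them, they meet at most four of the tiles crossed by $r$. But $r$ fully crosses at least nine tiles.
\end{proof}

\head{Definition 5: corridors and plans.}
A horizontal rod meeting a slab is a \emph{left rod} if it covers the column just left of the slab, and a \emph{right rod} if it covers the column just right of it. It is at least one of the two.

Consider the upper caps in one tile. Suppose that the cap in column $x$ is not on a left rod, and the cap in column $x'>x$ is not on a right rod. Then both rods cover both columns, so neither lies above the other and they coincide, a contradiction. We may therefore cut the tile vertically so that the caps before the cut are on left rods and those after it are on right rods. We give these caps the \emph{types} left and right. Lower caps are treated in the same way, and caps outside $\Gamma$ get the type left.

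Link two capped chambers in consecutive columns of a slab if their pillars occupy the same bands, their corresponding caps have the same types, and neither contains a chosen pillar. A \emph{corridor} is a maximal linked chain of capped chambers. A corridor starts in the first column of a slab, at a cut, at or just after a chosen pillar, or where the interval of pillars of a wall begins or ends. So there are at most $Cn$ corridors.

Read a corridor from left to right. A left cap can only move away from the chamber, and a right cap only towards it. Left caps are determined by the left rods, and right caps by the right rods. When a right cap moves, a rod starts at the new cap. When a left cap moves, a rod ends at the old cap. In both cases the site next to that end of the rod lies in the corridor, so distinct moves give distinct rod ends.

If the chosen pillar of a wall contains $\lceil\ell/2\rceil$ consecutive vacancies, we \emph{mark} one such stretch. Let $m$ be the number of marks. All the choices above are made by fixed rules.

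The \emph{plan} of $\omega$ lists the marks and, for each capped end of each corridor, its columns, its tile, its type, and whether it is upper or lower. The plan determines the pillars and the corridors, and hence $N$, $n$ and $m$. It has at most $Cn$ entries, each taken from a set of size at most $k^C|\Gamma|$. Therefore, for an absolute constant $C_1$,
\begin{equation}\label{plans}
\sum_{\rm plans}k^{-C_1n}\le e^{|\Gamma|}.
\end{equation}

\head{Proof of Lemma~\ref{l5} for $k^{-5/4}<q\le q_0$.}
Fix the plan and the positions of all caps, and hence the chambers. The rest of $\Gamma$ splits into maximal horizontal intervals, which we call gaps. We add an empty gap at each horizontal open edge adjacent to a chamber. The total weight is at most the product of the weights \eqref{interval} of the chambers and the gaps.

Call a gap long if it is adjacent to a chamber and has an open end or at least $\ell$ sites. By \eqref{gain}, capped chambers and long gaps have weight at most $e^{-c\theta}$. In the second case of Lemma~\ref{l6}(b), each row of the band contains a long gap with an end within distance $k$ of the wall. So there are at least $c\ell n$ capped chambers and long gaps in all.

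Each move of a cap forces a rod at one end of a gap. Such a gap has weight at most $q\le2qe^{-c\theta}$, and it serves at most two moves. With $j$ moves in all, the weight is thus at most $e^{-c\theta\ell n}(2q)^{j/2}$. Summing over the monotone positions of the caps at one end of a corridor gives at most
\[
\ell\sum_j\binom{\ell}{j}^2(2q)^{j/2}\le\ell\exp\{2\ell(2q)^{1/4}\}.
\]
So the plan has weight at most $\exp\{n(C\log k+Ckq^{1/4}-c\theta k)\}$.

In this regime $\theta k\ge k^{3/4}$ and $q^{1/4}/\theta\le\max\{2q_0^{1/4},k^{-1/16}\}$. For small $q_0$ the weight is therefore at most $k^{-C_1n}e^{-c\theta kn}$. We conclude by \eqref{plans} and Lemma~\ref{l6}(a). \qed

\medskip
From now on $q_0$ is fixed. For $q>q_0$ we have $\theta=p$, and the entropy of the caps is no longer small. The next lemma is the main estimate. It needs no lower bound on $p$.

\begin{lemma}\label{l7}
Fix $\eta\in(0,1)$, and let $k$ be large and $q>q_0$. Consider a plan in which $r_\eta$ corridors have at least $\eta\ell$ columns. The configurations with this plan have total weight at most
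\[
k^{Cn}\exp\{-c_\eta\,pk\,(m+r_\eta)\}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to single corridors.}
Sum over the vertical rods first. Each mark gives $p^{\ell/2}\le e^{-cpk}$. Apart from the marks, uncapped chambers and one-column corridors give at most $1$; for these corridors set $U=1$. Every other corridor gives the product $U$ of the weights \eqref{interval} of its chambers.

For one corridor, let $\alpha$ and $\beta$ denote the positions of all its left and right caps. Let $j(\alpha)$ and $j(\beta)$ be the numbers of moves. For a positive function $F(\alpha,\beta)$ put
\[
A=\max_\alpha\sum_\beta q^{j(\beta)}UF,\qquad A'=\max_\beta\sum_\alpha q^{j(\alpha)}U/F .
\]
We claim that the sum over the horizontal rods is at most $\prod\sqrt{AA'}$, the product being over the corridors.

Insert $\prod F$ in the sum, and build the horizontal rods slab by slab from the left. The choices at an entering open edge have total weight $1/\pi_0$, which cancels the factors $\pi_0^{1/2}$ of the horizontal open edges. In a slab, the left rods are already known, and so is $\alpha$ for each corridor. Choose $\beta$ for each corridor; this fixes the chambers.

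In each row of the slab at most one new rod starts. If it starts at the $i$-th site outside the chambers and the left rod, the row has weight $p^{i-1}q$. Together with the case of no new rod, these weights sum to at most $1$. If the start is prescribed by a move, the weight is at most $q$. Hence the sum with $\prod F$ inserted is at most $\prod A$. Sweeping from the right, the sum with $\prod F^{-1}$ inserted is at most $\prod A'$. The Cauchy--Schwarz inequality proves the claim.

It remains to choose $F$ so that $AA'\le k^C$ always, and $AA'\le k^Ce^{-c_\eta pk}$ for corridors of width $t\ge\eta\ell$. For $t=1$ take $F=1$. For $t\ge2$ there are two cases.

\smallskip
\emph{Step 2: all caps have the same type.}
By symmetry, let the type be right. Take $F=U$. Then $A'=1$ and $A=\sum_\beta q^{j(\beta)}U^2$. If one end is open, \eqref{gain} gives $A\le\ell\pi_0^t(1+q\ell)^t\le\ell e^{-cpt}$.

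Suppose both ends are capped. The heights $h_1\ge\dots\ge h_t$ of the chambers lie in an interval $W$ of $2\ell$ integers, all at least $\ell$. Let $d_x=h_{x-1}-h_x$, and let $J$ be the number of nonzero $d_x$. Then $j(\beta)\ge J$, and at most $\ell\prod(1+d_x)$ choices of $\beta$ have the given heights. By \eqref{renewal}, summing over $h_t,\dots,h_1$ in turn gives $\sum q^J\prod u(h_x)\le2\ell$. So it suffices to show that
\begin{equation}\label{wedge}
\prod_{x=2}^t(1+d_x)\prod_{x=1}^tu(h_x)\le k^Ce^{-cpt}.
\end{equation}

Write $u=\sum_ju_j$, where $u_j(jk+i)=\binom{i+j}{j}q^jp^i$ for $i\ge0$ and $u_j$ vanishes elsewhere. Each $u_j$ is unimodal, with a mode at $jk+\lfloor jp/q\rfloor$. At most one of these points lies in $W$; cut $W$ there. On each part, $u$ is the sum of a nondecreasing and a nonincreasing function. Let $\tilde u$ be the larger of the two. Then $\tilde u\le u\le2\tilde u$, and $W$ splits into at most four intervals on which $\tilde u$ is monotone.

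Let $g_0>\dots>g_J$ be the distinct heights. For all but at most three indices $i$, the values $g_{i-1}$ and $g_i$ lie in the same interval. For these,
\[
(g_{i-1}-g_i)\min\{\tilde u(g_{i-1}),\tilde u(g_i)\}\le S_i:=\sum_{g_i<h\le g_{i-1}}u(h).
\]
By monotonicity we can take these minima at distinct points. Also $\sum S_i\le1/q$, by \eqref{renewal}. If there are $J'\ge J-3$ such indices, the arithmetic--geometric mean inequality gives
\[
\prod_{i=1}^J(1+g_{i-1}-g_i)\prod_{i=0}^Ju(g_i)\le2\cdot4^Jk^3(q_0J')^{-J'}\le Ck^3e^{-J}.
\]
The other $t-J-1$ factors $u(h_x)$ are at most $e^{-cp}$. This proves \eqref{wedge}.

\smallskip
\emph{Step 3: one cap of each type.}
Group the columns into consecutive pairs, leaving out the last column if $t$ is odd. Let $d_i\ge0$ and $d_i'\ge0$ be the displacements of the left and right caps within the $i$-th pair. Put $\phi(d)=1-3^{-d}$ for $d\ge0$ and $\phi(d)=0$ for $d<0$. For a small constant $a>0$, take
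\[
\psi=1+a\phi,\qquad F=\prod_i\psi(d_i')/\psi(d_i).
\]

Let $h_0\ge\ell$ be the total height of the pillars of a chamber. Fix $\alpha$ and the right cap in the column preceding a pair, and write $d=d_i$. Let $\bar h$ be the height that the first chamber of the pair has if the right cap does not move. The sum over the right caps of the pair is at most $S/\psi(d)$, where
\[
S=\sum_{h=h_0}^{\bar h}\ \sum_{h'=h_0}^{h+d}q^{{\bf 1}[h<\bar h]}u(h)\;q^{{\bf 1}[h'<h+d]}u(h')\;\psi(h+d-h').
\]

Let $X$ be the first point $\ge h_0$ visited by the walk, and let $G$ be the number of consecutive unit steps that follow. Then $G$ is independent of $X$, and $\Prob(G=i)=qp^i$. For $h_0\le h\le\bar h<h_0+k$,
\[
q^{{\bf 1}[h<\bar h]}u(h)=\Prob\big(X\le\bar h,\ \min\{X+G,\bar h\}=h\big).
\]
Use this for both sums, with an independent copy $(X',G')$ for the second. Put $Y=X+G-X'-G'$, a symmetric variable. Since $\psi$ is nondecreasing and $h\le X+G$,
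\[
S\le\Prob(X'\le X+G+d)+a\,\mathbb E\,\phi(d+Y).
\]

For $d,y\ge1$ one checks that $\phi(d+y)+\phi(d-y)\le2\phi(d)-3^{-d}$, treating $y\le d$ and $y>d$ separately. Also $\Prob(Y\ne0)\ge p$, because no atom of $G$ exceeds $q$. Hence $S\le\psi(d)-\frac12ap\,3^{-d}$ for $d\ge1$.

For $d=0$, let $\kappa=\Prob(X'>X)=\frac12\Prob(X'\ne X)$. We have $\Prob(X=h)\le u(h)$, so \eqref{gain} gives $\kappa\ge cp$. Moreover $\Prob(X'>X+G)\ge q\kappa$ and $\Prob(Y>0)\le\kappa+p$. Thus $S\le1-q_0\kappa+a(\kappa+p)\le1-cp$ if $a$ is small. In all cases,
\[
S/\psi(d)\le\exp\{-cp\,3^{-d}\}.
\]

We treat the first column of the corridor as a move from $\bar h=h_0+2\ell$, at the price of a factor $1/q$. The sum over an unpaired column is at most $1$, by \eqref{renewal}. Therefore
\[
A\le q_0^{-1}\max_\alpha\exp\Big\{-cp\sum_i3^{-d_i}\Big\}.
\]
The same bound holds for $A'$, with $d_i'$ in place of $d_i$. Finally, $\sum d_i\le\ell$ and $\sum d_i'\le\ell$. If $t\ge\eta\ell$, convexity gives $\sum3^{-d_i}\ge c_\eta k$, and likewise for $d_i'$.
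\end{proof}

\head{Proof of Lemma~\ref{l5} for $q>q_0$.}
Put $M=N/\ell+m$. Let $M^*$ be the same quantity for the reflected construction, in which rows and columns are exchanged. We claim that
\begin{equation}\label{dichotomy}
n\le C(M+M^*).
\end{equation}
At most $CM$ walls are marked or fall in the first case of Lemma~\ref{l6}(b). Consider any other wall. The vacancies of its chosen pillar form an interval, so at least $\ell/2$ sites of the pillar are covered by vertical rods. Its block then has no $+$ side, and the tile given by Lemma~\ref{l6}(b) lies in $\Gamma$. That tile meets no vertical rod, so its rows are pillars of the reflected construction. In at least $\ell/2$ of these rows, the reflected chamber has a cap within distance $k$ of the wall. This proves \eqref{dichotomy}.

By symmetry it suffices to sum over configurations with $M\ge M^*$. Then $n\le CM$, and there are at most $C_2M$ corridors, for an absolute constant $C_2\ge1$. Take $\eta=1/(2C_2)$. The corridors with fewer than $\eta\ell$ columns contain at most $\ell M/2$ chambers. Hence $m+r_\eta\ge M/2\ge cn$.

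By Lemma~\ref{l7}, the plan has weight at most $k^{Cn}e^{-cpkn}$. Since $pk\ge(K/2)\log k$, this is at most $k^{-C_1n}e^{-cpkn/2}$ for large $K$. We conclude by \eqref{plans} and Lemma~\ref{l6}(a). \qed

\section{Existence of nematic order}\label{s7}

We prove Theorem~\ref{t1}. By Lemma~\ref{l4}, Lemma~\ref{l3} applies with $\tau=c\theta k$. The \emph{hull} of a contour is the union of its blocks and its interiors.

\head{Construction of the states.}
Under $\mu_\Lambda^+$, the external contours are distributed as the outermost contours of the gas \eqref{polymer}. Let $B$ be a finite set of blocks, and consider the contours of the gas whose hulls meet $B$ or are adjacent to it. The probability that they form a given family is the product of their activities times $e^{-\Phi}$. Here $\Phi$ is the sum over the clusters containing a contour that is incompatible with the family, or whose hull meets $B$ or is adjacent to it.

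By the cluster bound, these probabilities converge as $\Lambda^c$ recedes to infinity. For two distant sets $B$ they factorize, up to an error exponentially small in the distance. By Lemma~\ref{l2}, the conditional law of the rods in $B$, given the external contours, depends only on the family associated with $B$. Distant sets with disjoint families are conditionally independent.

Hence $\mu_\Lambda^+$ converges to a Gibbs state $\mu_+$. It is invariant under block translations, and its covariances decay exponentially. Its reflection is $\mu_-$.

A $k\times k$ square meets at most four blocks. With probability at least $1-e^{-c\theta k}$, no hull meets them. On this event their edge states are independent, with law $\pi$ on the left and right sides. The law of the rods in them then has density at most $\prod P_+/H_+\le(1-\varepsilon)^{-4}$ with respect to $\nu_+$. This proves (b). Under $\nu_+$ the square is empty with probability at most $p^{k^2}$, so $\mu_+\ne\mu_-$.

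\head{Periodic states.}
From here on, implied constants in $O(\cdot)$ may depend on all parameters except the size of the region. Suppose that a measure satisfies the Gibbs equations within distance $2k$ of a square $V$ with $a$ sites. Then the probability that the rods meeting $V$ form a given set $\xi$, with $v$ vacancies in $V$, is
\begin{equation}\label{compare}
e^{O(\sqrt a)}\,p^vq^{|\xi|}/\Sigma_V,\qquad \Sigma_V=\sum_\xi p^vq^{|\xi|}.
\end{equation}
To see this, condition on the rods at distance more than $k$ from $V$. Only $O(\sqrt a)$ of the remaining possible rods are not contained in $V$.

Let $\mu$ be a periodic Gibbs state. We first show that all its contours are almost surely finite. Suppose not, and let $V_j$ be a square of $j\times j$ blocks. By periodicity there is $\delta>0$ such that, for all $R$ and all large $j$, the following event $E$ has $\mu(E)\ge\delta$: at least $\delta j^2$ blocks of $V_j$ belong to contours of size at least $R$.

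The event $E$ depends on the labels within $R$ blocks of $V_j$. Let $\Lambda$ be $V_j$ with $R+5$ extra layers. By \eqref{compare}, $\mu(E)\le e^{O(j)}\mu_\Lambda^+(E)$.

Now multiply $\varphi(\gamma)$ by $e^{|\gamma|}$ whenever $|\gamma|\ge R$. Lemma~\ref{l3} still applies, with a constant $f_R$ in place of $f$. Each activity $\zeta(\gamma)$ is unchanged once $R$ is large, so $f_R\to f$ by the cluster bound. By Markov's inequality and \eqref{stable},
\[
\mu(E)\le\exp\{(f_R-f-\delta)j^2+O(j)\}.
\]
For large $R$ this contradicts $\mu(E)\ge\delta$.

Next take $V_j$ centred at the origin. Remove from it all contours that meet its complement or are adjacent to it. Let $\Lambda$ be the component of the origin in what remains. Since contours are finite, $\Lambda$ contains any given finite set with probability tending to $1$. The blocks of its inner boundary are correct and have a common sign.

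The event that $\Lambda=\Lambda_0$, with sign $\pm$, is the intersection of the $\pm$ boundary condition for $\Lambda_0$ with an event that depends only on the labels outside $\Lambda_0$. By Lemma~\ref{l2}, the conditional law inside is $\mu_{\Lambda_0}^\pm$. Let $j\to\infty$ along a subsequence on which the probability of the sign $+$ converges. This proves (c).

Finally, any lattice translate of $\mu_+$ is a periodic Gibbs state with decaying covariances. By (c) it equals $\mu_+$ or $\mu_-$, and by (b) it equals $\mu_+$. This completes the proof of (a). \qed

\section{Loss of alignment near close packing}\label{s8}

We prove Theorem~\ref{t2}. Its hypothesis gives $p\le z^{-1/k}\le(1-\delta/2)k^{-1}\log k$. We keep $L=\ell k^8$ and use \eqref{compare} for a large square $V$ with $a$ sites, made of blocks.

Let $j=\lfloor k/\log k\rfloor$. A rectangle of height $k$ and width $k+j$ can be filled in $j+1$ ways by $j$ vertical rods and one square of $k$ horizontal rods. Paving $V$ with such rectangles gives, for $k\ge k_0(\delta)$,
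\begin{equation}\label{lower}
\log\Sigma_V\ge\frac{a\log j}{k(k+j)}+\frac ak\log q-O(\sqrt a)\ge\frac{\delta\,a\log k}{4k^2}-O(\sqrt a).
\end{equation}

Given the rods that cross the boundary of $V$, a lexicographic scan encodes a configuration with $v$ vacancies by a word in three letters, of length at most $a/k+v$. Since $3p\le k^{-1/2}$, the configurations with $v\ge4a/(k\log k)$ have total weight at most
\[
e^{O(\sqrt a)}\,3^{a/k}\sum_{v\ge4a/(k\log k)}(3p)^v\le e^{O(\sqrt a)}.
\]

Now consider a configuration $\xi$ with fewer vacancies, in which at most $\kappa a$ of the $k\times k$ squares in $V$ meet rods of both orientations. Regard $\xi$ as an element of $\Omega(\Gamma)$, where $\Gamma$ is $V$ with two extra layers of blocks and sign $+$. This changes its weight by a factor $e^{O(\sqrt a)}$.

Away from the boundary, each wall and each tile containing a cap belongs to a pair of equal or adjacent tiles that contains a pillar and meets a horizontal rod. At most $Cv/\ell$ such pairs contain an entirely vacant pillar. Each of the others meets rods of both orientations, and lies in at least $k^2/2$ squares of side $k$. Each square contains at most $C$ pairs. Hence
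\[
n\le C\Big(\kappa+\frac1{\log k}\Big)\frac a{k^2}+O(\sqrt a).
\]
By Lemma~\ref{l7} and \eqref{plans}, these configurations have total weight at most
\[
\exp\big\{C(\kappa\log k+1)\,a/k^2+O(\sqrt a)\big\}.
\]

Choose $\kappa=c\delta$ with $c$ small, and compare with \eqref{lower}. For $k\ge k_0(\delta)$, the probability that at most $\kappa a$ squares meet rods of both orientations is exponentially small in $a$. The Borel--Cantelli lemma completes the proof. \qed

\end{document}
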